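# A first-order quantum phase transition in the dilute spin-1 Bose gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional spin-1 Bose gas with antiferromagnetic interactions in a uniform magnetic field, at small fixed density and in the thermodynamic limit. We prove that its many-body ground-state energy has a kink along a critical surface, across which the magnetization and the population of the spin-0 component jump. At fixed magnetization the ground state is essentially two-component in weak fields. In stronger fields it separates into domains of two distinct phases. The proof is a Peierls argument that needs no symmetry between the phases, spectral gap, reflection positivity or cluster expansion. Its main tool is a many-body version of the mass redistribution of Lin and Chern.

## 1 Introduction

Spin-1 atoms in an optical trap condense with all three Zeeman components available [Ho, St]. If the interaction is antiferromagnetic, as in sodium, and the magnetization is fixed, the component $j=0$ appears only above a critical quadratic Zeeman energy $q$ [Ja]. Lin and Chern [LC2] proved that this passage from a two-component (2C) to a three-component (3C) ground state occurs for the trapped Gross–Pitaevskii functional. They left open the shape of the critical curve, and whether different ground states coexist on it. For large samples, mean-field theory predicts that the 3C state consists of spin domains [MAK]. Chern, Chou and Shieh [CCS] derived the corresponding phase diagram and interface energy by Γ-convergence, and such domains have been observed [JG].

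These theorems concern the mean-field functional. Whether the gas itself has a phase transition is a different question. Energy asymptotics of the kind known for dilute gases and mixtures [LY, MNO, Ol] cannot decide it, because an arbitrarily small error term can round off a kink. Recent work on condensation at fixed density [OA] concerns the spinless gas. Rigorous theories of first-order transitions expand around gapped classical ground states [BKU, DFF] or, for classical systems, use cluster expansions [LMP] or reflection positivity [BK, HJLP]. Here both phases are expected to be gapless superfluids, and no symmetry exchanges them.

We prove that the many-body spin-1 gas does have this transition, and that it is of first order. To our knowledge this has not been established before.

### 1.1 Many-body model

Let $\Lambda=(\mathbb R/L\mathbb Z)^3$, where for convenience $L$ is a power of 2. On the bosonic Fock space over $L^2(\Lambda;\mathbb C^3)$ consider

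$$H=\sum_i\big(-\Delta_i+qS_i^2-pS_i-\mu\big)+\sum_{i<k}V_\nu(x_i-x_k),\qquad V_\nu(x)=\nu^2V(\nu x).$$

Here $S=\mathrm{diag}(1,0,-1)$ and $V=v_0\Pi_0+v_1\Pi_1+v_2\Pi_2$, where $\Pi_J$ projects the pair onto total spin $J$. We make two assumptions.

- **(A1)** The $v_J$ are bounded, radial and compactly supported, and $0\le v_0\le v_2\le v_1\le Cv_0$.
- **(A2)** The scattering lengths of $v_0$ and $v_2$ satisfy $0<a_0<a_2$.

*Remarks.*

1. Rescaling $x$ by $\nu$ gives a gas with the fixed interaction $V$ and density of order $\nu^{-2}$. Thus large $\nu$ means low density, and our unit of length is the healing length. **We keep $\nu$ fixed as $L\to\infty$.**
2. The choice $v_1=v_2=v$, $v_0=\theta v$ with $0<\theta<1$ realizes every ratio $a_0/a_2\in(0,1)$. The potential $v_1$ does not act on s-waves.

Write $\lambda=(\mu,p,q)$ and
$$e_{\nu,L}(\lambda)=\frac{\inf\operatorname{spec}H}{\nu L^3},\qquad e_\nu=\lim_{L\to\infty}e_{\nu,L}.$$
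If instead $\mu=p=0$ and the particle number and total $S$ are fixed at about $\nu L^3\rho$ and $\nu L^3m$, with $|m|<\rho$, the ground-state energy divided by $\nu L^3$ tends to
$$f_\nu(\rho,m,q)=\max_{\mu,p}\{e_\nu(\mu,p,q)+\mu\rho+pm\}.$$
These facts follow from the usual subadditivity argument [Ru, §3.5].

For a vector of densities $r=(r_1,r_0,r_{-1})$, let $|r|$ be its $\ell^1$ norm and $m(r)=r_1-r_{-1}$. The function $e_\nu$ is concave. Let $\mathcal R_\nu(\lambda)$ be the set of $r$ for which $(-\sum_j r_j,\,-m(r),\,r_1+r_{-1})$ is a supergradient of $e_\nu$ at $\lambda$. It contains every limit, as $L\to\infty$, of the mean densities of ground states, measured in units of $\nu$.

### 1.2 Reduced model

Put $c_n=\frac{4\pi}3(a_0+2a_2)$ and $c_s=\frac{4\pi}3(a_2-a_0)$. With $r_j=u_j^2$, the bulk energy density of [LC2], including the Lagrange multipliers, is
$$W(r)=c_n|r|^2+c_s\big[2r_0(\sqrt{r_1}-\sqrt{r_{-1}})^2+m(r)^2\big]+q(r_1+r_{-1})-p\,m(r)-\mu|r|.$$
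Its first two terms equal $4\pi a_2|r|^2-c_s(r_0+2\sqrt{r_1r_{-1}})^2$. We call the minimizers of $W$ on $[0,\infty)^3$ *wells*.

Let $r^P$ be the minimizer on the axis $r_{\pm1}=0$ (the polar state), and $r^Z$ the minimizer on the face $r_0=0$ (the magnetized state). For $\mu,p>0$, Lemma 2.1 gives a number $q_\infty(\mu,p)>0$ such that the only well is $r^Z$ for $0\le q<q_\infty$ and $r^P$ for $q>q_\infty$. At $q=q_\infty$ both are wells, and we call $\lambda$ a *coexistence point*.

### 1.3 Main theorems

**Theorem 1.1 (first-order transition).** *Let $\mathcal K\subset(0,\infty)^2$ be compact, let $\bar q>\max_{\mathcal K}q_\infty$, and let $\delta>0$ be small. For every sufficiently large $\nu$ there is a continuous function $q_\nu$ on $\mathcal K$, with $|q_\nu-q_\infty|\le\delta$, such that for $(\mu,p)\in\mathcal K$ and $0\le q\le\bar q$:*

1. *if $q<q_\nu$, all of $\mathcal R_\nu(\lambda)$ lies within $\delta$ of $r^Z$;*
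2. *if $q>q_\nu$, all of $\mathcal R_\nu(\lambda)$ lies within $\delta$ of $r^P$;*
3. *if $q=q_\nu$, then $\mathcal R_\nu(\lambda)$ contains a point within $\delta$ of each.*

*In particular, $e_\nu$ is not differentiable in $p$ or in $q$ on the surface $q=q_\nu(\mu,p)$.*

Next we fix the magnetization, as in [LC2]. For a function $\chi$, let $r_j[\chi]$ be $\nu^{-1}\sum\chi(x_i)$, the sum running over the particles of spin $j$. Fix a smooth probability density $\chi_0$ supported inside the unit cube centered at $0$, and define the local density $r(x)=r[\chi_0(\cdot-x)]$. Set
$$q_c(M)=2c_n\Big(\sqrt{1+c_sM^2/c_n}-1\Big).$$

**Theorem 1.2 (phase separation).** *Fix $0<M<1$, $q\ge0$ and a small $\delta>0$, and let $\nu$ be sufficiently large. Take any sequence of ground states with fixed particle number $\sim\nu L^3$ and total $S\sim\nu L^3M$. Let probabilities refer to the particle distribution averaged over translations.*

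*(a) If $q<q_c(M)$, then $\limsup_{L}\mathbb E\big|r(x)-(\tfrac{1+M}2,0,\tfrac{1-M}2)\big|\le\delta$.*

*(b) If $q>q_c(M)$, there is a unique coexistence point $(\mu,p,q)$ such that*
$$(1,M)=\sum_{\alpha=P,Z}\theta^\alpha\big(|r^\alpha|,m(r^\alpha)\big),\qquad\theta^\alpha>0,\quad\theta^P+\theta^Z=1.$$
*The function $f_\nu(\cdot,\cdot,q)$ is exactly affine on a segment through $(1,M)$ whose ends lie within $\delta$ of these two points. Moreover, there are $R_L\to\infty$ such that for large $L$, $|x-y|\le R_L$ and $\alpha=P,Z$,*
$$\mathbb P\big(|r(x)-r^\alpha|\le\delta\ \text{ and }\ |r(y)-r^\alpha|\le\delta\big)\ge\theta^\alpha-\delta .$$

Thus the 3C ground state consists of polar and magnetized domains whose size diverges with $L$.

The idea of the proof is as follows. We observe the domain walls that meet a sparse grid, which costs little energy, and we cut them out, which gains energy proportional to their area. The remaining polar region is completed to a state on the whole torus by gluing in an independent polar state. The magnetized region is completed likewise. Neither new state can lie below the ground-state energy, so large walls must be rare.

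Section 2 states the local energy bounds, which are proved in the appendix. Section 3 develops the redistribution and gluing estimates, and Section 4 proves the theorems.

## 2 Preliminaries

### 2.1 Notation

A configuration $X$ is a finite set of points $\xi=(x,j)$. Fock space is $L^2(dX)$, where $dX=\sum_N\frac1{N!}d\xi_1\cdots d\xi_N$.

Multiply the spin vector $|0\rangle$ by $i$. Then $\Pi_0$ projects onto $(|1,-1\rangle+|-1,1\rangle+|0,0\rangle)/\sqrt3$. By (A1),
$$V=v_2-(v_2-v_0)\Pi_0+\tfrac12(v_1-v_2)(1-\text{spin exchange})$$
has nonpositive off-diagonal entries. (A similar sign structure is used on the lattice in [KT].) Hence replacing $\Psi$ by $|\Psi|$ does not raise the energy, and we may work with $F=|\Psi|^2$.

A *state* is a function $F\ge0$, with bounded particle number, such that $\sqrt F$ is $H^1$ in each sector. We write $|F|=\int F$ and $F\{A\}=\int_AF$. If $|F|=1$, we call $F$ normalized and write $\mathbb E$ for its expectation. Put $F_\xi(X)=F(X+\xi)$ and $F_{\xi\xi'}(X)=F(X+\xi+\xi')$. Define
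$$\rho_{F,j}(x)=\frac1\nu\int F_{(x,j)}\,dX,\qquad T_F(x)=\frac1\nu\sum_j\int\big|\nabla_x\sqrt{F_{(x,j)}}\big|^2dX,$$
$$I_F(x)=\frac1{2\nu}\iint\langle\Phi,V_\nu(x-y)\Phi\rangle\,dX\,dy\ \ge0,\qquad \Phi_{jk}=\sqrt{F_{(x,j)(y,k)}},$$
and $\rho_F=\sum_j\rho_{F,j}$. For $B\subset\Lambda$, the energy, the excess energy and the absolute energy in $B$ are
$$\mathcal E_B(F)=\int_B\Big(T_F+I_F+\sum_j(qj^2-pj-\mu)\rho_{F,j}\Big),$$
$$\mathcal X_B(F)=\mathcal E_B(F)-e_{\nu,L}|B||F|,\qquad \mathcal A_B(F)=\int_B(T_F+I_F+\rho_F)+|B||F|.$$
All three are additive in $B$. The variational principle says that $\mathcal X_\Lambda(F)\ge0$.

We fix a reference point $\lambda_*$. Unless stated otherwise, $W$, its wells and $W_*=\min W$ refer to $\lambda_*$. The symbol $o(1)$ refers to the limit $\nu,L\to\infty$, $\lambda\to\lambda_*$, with all other parameters fixed. It is uniform in the state. Constants $C,c$ depend only on $V$, $\chi_0$ and $\lambda_*$ unless indicated. Distances to sets are taken in the sup norm.

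For a cube $B$, let $N_B$ be the number of particles in $B$, and let
$$d_B(X,r)=\sup\Big\{\big|r[\chi]-r\textstyle\int\chi\big|:\ \chi\in C_c^1(B),\ |\nabla\chi|\le1\Big\}.$$
This quantity increases with $B$. We write $d_B^\alpha=d_B(X,r^\alpha)$, and $d_B$ for the minimum of $d_B(X,r)$ over the wells.

### 2.2 Basic properties

**Lemma 2.1.** *If $p>0$, every well is $r^P$ or $r^Z$. If also $\mu>0$, there is a continuous function $q_\infty(\mu,p)>0$ as in §1.2, and $m(r^Z)>0$ at $q=q_\infty$.*

*Proof.* On the axis and on the face, $W$ is a strictly convex quadratic. Suppose that $r_0>0$ and $s=r_1+r_{-1}>0$. Put $\theta=s/|r|$, $r'=(r_1,0,r_{-1})/\theta$ and $r''=(0,|r|,0)$. Then
$$W(r)=\theta W(r')+(1-\theta)W(r'')+c_sr_0(\sqrt{r_1}-\sqrt{r_{-1}})^4/s .$$
If $r$ were a well, $r'$ would be a nonzero well with $m(r')=0$. This is impossible, since on the face $\partial_mW=-p$ at $m=0$.

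Now $W(r^P)=-\mu^2/4c_n$ does not depend on $q$. The value $W(r^Z)$ is smaller than this at $q=0$, and it increases strictly with $q$ until it reaches $0$. The remaining assertions follow. ∎

**Lemma 2.2.** *For a cube $B$ of given size, $K\ge1$ and all large $\nu$,*
$$\frac1\nu\int N_B\,1\{N_B>K\nu|B|\}\,F\,dX\le\frac CK\int_B(T_F+I_F).$$

*Proof.* Fix the particles outside $B$, drop their interaction, and use $V\ge v_0$. This leaves the spinless Neumann problem, whose ground-state energy $E(N)$ is the same with or without Bose symmetry.

By [LY, Theorem 3.2], a gas of density $\varrho$ and scattering length $a$ in a Neumann cube has energy per particle at least $4\pi\varrho a(1-CY^{1/17})$. This holds if $Y=4\pi\varrho a^3/3$ is small and the side exceeds $C'aY^{-6/17}$. It applies to $N_1=\lceil K\nu|B|\rceil$ particles, because $Y\asymp\nu^{-2}$ and $a=a_0/\nu$. Superadditivity then gives $E(N)\ge\lfloor N/N_1\rfloor E(N_1)\ge\pi a_0KN$ for $N\ge N_1$. ∎

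The next two propositions are proved in the appendix, for arbitrary $\lambda_*\in\mathbb R^3$.

**Proposition 2.3.** *For a cube $B$ and $\zeta>0$ there is $c(|B|,\zeta)>0$ such that every state satisfies*
$$\mathcal E_B(F)\ge\big(W_*|B|-o(1)\big)|F|+c(|B|,\zeta)\,F\{d_B>\zeta\}.$$

**Proposition 2.4.** *For each $r\in[0,\infty)^3$ there are normalized translation-invariant states $G$ with $\mathcal E_\Lambda(G)\le(W(r)+o(1))L^3$ and $\mathbb E\,d_u(X,r)=o(1)$ for unit cubes $u$.*

Together they give $e_{\nu,L}=W_*+o(1)$. Hence $|\mathcal X_B|\le C\mathcal A_B$, and
$$\mathcal X_B(F)\ge c(|B|,\zeta)\,F\{d_B>\zeta\}-o(1)|F|.\tag{2.1}$$

The error in (2.1) adds up in proportion to volume. We can therefore afford to use it for the comparison of energies only near domain walls.

## 3 Mass Redistribution and Gluing

### 3.1 Mass redistribution

The principle of [LC1] is that redistributing densities among components does not raise the kinetic energy. We apply it on configuration space.

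Let $\mathsf K$ be a Markov operator, that is, a positive linear map preserving integrals. Since $\sqrt{fg}=\inf_{s>0}\frac12(sf+g/s)$, we have $\mathsf K\sqrt{fg}\le\sqrt{\mathsf Kf\,\mathsf Kg}$. Hence
$$\int\sqrt{\mathsf Kf\,\mathsf Kg}\ge\int\sqrt{fg},\qquad\big\|\sqrt{\mathsf Kf}-\sqrt{\mathsf Kg}\big\|_2\le\big\|\sqrt f-\sqrt g\big\|_2.\tag{3.1}$$
By difference quotients, $\mathsf K$ does not increase $\|\nabla_x\sqrt{f_x}\|_2$. By the sign of the off-diagonal entries of $V$, it does not increase $\int\langle\Phi,V\Phi\rangle$ either. Summation is a special case, so $T$ and $I$ are subadditive in the state. In particular, averaging over translations does not raise the energy.

Let $\vartheta:\Lambda\to[0,\pi/2]$ be Lipschitz, put $\phi=\sin^2\vartheta$, and let $G$ be normalized. Sample $F$ and $G$ independently. Keep each particle of $F$ with probability $\phi(x)$ and each particle of $G$ with probability $1-\phi(x)$, and take the union. This defines a Markov operator $\mathsf K$ and a state $F\#G=\mathsf K(F\otimes G)$.

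A particle at $\xi=(x,j)$ comes from one of the two samples. Therefore
$$(F\#G)_\xi=\phi(x)A_\xi+(1-\phi(x))A'_\xi,\qquad A_\xi=\mathsf K(F_\xi\otimes G),\quad A'_\xi=\mathsf K(F\otimes G_\xi).\tag{3.2}$$
For $b=(a^2\sin^2\vartheta+a'^2\cos^2\vartheta)^{1/2}$ with $a,a'\ge0$, we have
$$b\nabla b=a\sin^2\vartheta\,\nabla a+a'\cos^2\vartheta\,\nabla a'+\sin\vartheta\cos\vartheta\,(a^2-a'^2)\nabla\vartheta.$$
The vector $(a\sin^2\vartheta,\ a'\cos^2\vartheta,\ \sin\vartheta\cos\vartheta\sqrt{a^2+a'^2})$ has length $b$. Cauchy–Schwarz thus gives
$$|\nabla b|^2\le|\nabla a|^2+|\nabla a'|^2+2|\nabla\vartheta|^2(a-a')^2.$$
For normalized $F$, (3.1) and (3.2) now yield
$$T_{F\#G}\le T_F+T_G+\frac2\nu|\nabla\vartheta|^2\sum_j\Big\|\sqrt{A_{(x,j)}}-\sqrt{A'_{(x,j)}}\Big\|_2^2.\tag{3.3}$$
Where $\phi$ is locally $1$, or locally $0$, only $T_F$, or only $T_G$, is needed on the right.

The two-particle function splits similarly into four terms. Using $V\le v_1$ on the two mixed terms, and writing $v_{1,\nu}=\nu^2v_1(\nu\,\cdot)$, we get
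$$\int I_{F\#G}\le\int\big(\phi I_F+(1-\phi)I_G\big)+\nu\iint v_{1,\nu}(x-y)\,\phi(x)(1-\phi(y))\,\rho_F(x)\rho_G(y).\tag{3.4}$$
Note that $\nu\int v_{1,\nu}=\int v_1$.

**Lemma 3.1.** *If $B$ is a union of cubes from a unit tiling, then for large $\nu$ every state satisfies*
$$\mathcal A_B(F)\le C|B||F|+C\,\mathcal X_\Lambda(F).$$

*Proof.* Let $g=\frac12e^{-\operatorname{dist}(x,B)}$ and $\phi=1-g$, and let $G$ be the vacuum. Then $|\nabla\sqrt\phi|\le g$. By (3.2),
$$T_{F\#G}\le\big(\sqrt{\phi T_F}+g\sqrt{\rho_F}\big)^2\le(1-g/2)T_F+3g\rho_F .$$
Together with (3.4), this gives
$$0\le\mathcal X_\Lambda(F\#G)\le\mathcal X_\Lambda(F)-\tfrac12\int g\,(T_F+I_F)+C\int g\rho_F.$$
On each unit cube $g$ varies by a bounded factor. Lemma 2.2 therefore gives
$$\int g\rho_F\le CK|F|\int g+\frac CK\int g\,(T_F+I_F).$$
Choose $K$ large and use $\int g\le C|B|$. ∎

### 3.2 Gluing two states of the same phase

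Let $\varepsilon$ be a small negative power of 2, and put $\zeta=\varepsilon^6$. Subdivide a unit tiling into closed *cells* of side $\varepsilon$. Let $U$ be a union of cells. Let $\mathcal L$ consist of the cells that are not in $U$ but touch it, and let $\mathcal L^+$ consist of $\mathcal L$ and the cells touching it.

**Lemma 3.2.** *Let $r^\alpha$ be a well and $Y$ a union of unit cubes. Suppose that:*

1. *every cell of $\mathcal L$ touches a cell that is in neither $U$ nor $\mathcal L$;*
2. *$d^\alpha_u\le2\zeta$ on the support of $F$, for every unit cube $u\not\subset Y$ containing a cell of $\mathcal L^+$;*
3. *$G$ is normalized and translation invariant, with $\mathcal X_\Lambda(G)\le L^3$ and $\mathbb E\,d_u^\alpha\le\zeta$ for unit cubes $u$.*

*Define*
$$\vartheta=\frac\pi2\Big(1-\frac{\operatorname{dist}(x,U)}\varepsilon\Big)_+\min\{1,\operatorname{dist}(x,Y)\},\qquad E=\mathcal L^+\cup\{\operatorname{dist}(\cdot,Y)\le2\}.$$
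*Then for $\nu\ge\nu_0(\varepsilon)$, with $C$ independent of $\varepsilon$,*
$$\mathcal X_\Lambda(F\#G)\le\mathcal X_U(F)+|F|\,\mathcal X_{\Lambda\setminus U}(G)+C\mathcal A_E(F).$$

*Proof.* By homogeneity we may take $|F|=1$. The densities $T_G$, $I_G$, $\rho_G$ are constant, and they are bounded by $C$ by Lemma 3.1.

Within distance $\varepsilon$ of a point outside $E$, the function $\phi$ is constant and equals $1_U$. So by (3.2)–(3.4), it suffices to bound the integral of the last term of (3.3) by $C\mathcal A_E(F)$. That term vanishes outside $E$. Where $|\nabla\vartheta|\le C$, it is at most $C(\rho_F+\rho_G)$.

For a cell $c\subset\mathcal L$, let $\hat c$ be the concentric cube of side $3\varepsilon$. We have $|\nabla\vartheta|\le C$ outside $\mathcal L$. The same bound holds on $c$ if $\hat c$ meets $Y$, because then $\operatorname{dist}(\cdot,Y)\le2\varepsilon$ on $c$.

There remain the cells $c\subset\mathcal L$ with $\operatorname{dist}(\hat c,Y)\ge\varepsilon$. On them $|\nabla\vartheta|\le C/\varepsilon$. The cube $\hat c$ contains a cell on which $\phi=0$, by hypothesis 1, and a cell of $U$, on which $\phi\ge\varepsilon^2$. We claim that
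$$\frac1\nu\int_c\Big\|\sqrt{A'_{(x,j)}}-\sqrt{\nu r_j^\alpha\,F\#G}\Big\|_2^2dx\le C\varepsilon^2\int_{\hat c}T_G+C\varepsilon^5,\tag{3.5}$$
and that the same holds for $A$ with $T_F$ in place of $T_G$.

Let $\chi$ be a smooth probability density in the cell where $\phi\ge\varepsilon^2$, with $\chi\le C\varepsilon^{-3}$ and $|\nabla\chi|\le C\varepsilon^{-4}$. Put $\bar A=\int\chi(y)A'_{(y,j)}dy$. By (3.1) and the Poincaré inequality on $\hat c$,
$$\int_c\Big\|\sqrt{A'_{(x,j)}}-\sqrt{\bar A}\Big\|_2^2dx\le\int_c\!\int\chi(y)\Big\|\sqrt{G_{(x,j)}}-\sqrt{G_{(y,j)}}\Big\|_2^2dy\,dx\le C\nu\varepsilon^2\int_{\hat c}T_G .$$

Let $Q$ be the sum of $\chi/\phi$ over the *discarded* spin-$j$ particles of $G$. A particle of $G$ at $y$ is discarded with probability $\phi(y)$, and it then leaves no trace in the output. Hence $\bar A$ is the law of the output weighted by $Q$.

Given the sample of $G$, the variable $Q$ has mean $\nu r_j[\chi]$. Its conditional variance has expectation at most $C\nu\varepsilon^{-5}$. Using $(\sqrt s-\sqrt t)^2\le|s-t|$, we obtain
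$$\Big\|\sqrt{\bar A}-\sqrt{\nu r_j^\alpha\,F\#G}\Big\|_2^2\le\mathbb E|Q-\nu r_j^\alpha|\le C\nu\varepsilon^{-4}\zeta+C(\nu\varepsilon^{-5})^{1/2}\le C\nu\varepsilon^2 .$$
This proves (3.5). For $A$, use the cell where $\phi=0$, in which every particle of $F$ is discarded, together with hypothesis 2.

By the triangle inequality, the cell $c$ contributes at most $C\int_{\hat c}(T_F+T_G)+C\varepsilon^3\le C\mathcal A_{\hat c}(F)$. The cubes $\hat c$ lie in $E$ and have bounded overlap, so we may sum over $c$. ∎

## 4 The Phase Transition Phenomenon

Both theorems follow from a long-range order estimate, which we prove in §4.2.

**Proposition 4.1.** *Let $\lambda_*$ have $p>0$ and $q\ge0$, and let $\delta>0$. There is $\eta>0$ with the following property. Suppose that $\nu,L\ge1/\eta$ and $|\lambda-\lambda_*|\le\eta$. Let $F$ be normalized and translation invariant, with $\mathcal X_\Lambda(F)=\kappa L^3$. If $\kappa(1+|x-y|)\le\eta$, then*
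$$\mathbb E\min_{\text{wells }r^\alpha}\big(|r(x)-r^\alpha|+|r(y)-r^\alpha|\big)\le\delta.$$

### 4.1 Proof of the main theorems

*Proof of Theorem 1.1.* Take a ground state of $H$ with definite particle number and total $S$, and average $|\Psi|^2$ over translations. Then $\kappa=0$, so Proposition 4.1 applies to all $x,y$. We use it with a small $\delta'$.

Let $\bar r$ be the spatial average of $r(y)$. Then $\mathbb E|\bar r-r(x)|\le\delta'$, and hence $\mathbb E\min_\alpha|\bar r-r^\alpha|\le2\delta'$.

The number $m(\bar r)$ is not random. If there are two wells, their magnetizations differ, so one of them is surely at distance at least $m(r^Z)/2$ from $\bar r$. Therefore $\mathbb E\bar r$ lies within $C\delta'$ of a single well.

Now $\mathbb E\bar r$ determines a supergradient of $e_{\nu,L}$. At points where $e_\nu$ is differentiable, these supergradients converge to $\nabla e_\nu$. At any point, the superdifferential is the convex hull of the limits of nearby gradients [Ro, Theorems 24.5 and 25.6].

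Let $B^P$ and $B^Z$ be the closed $\delta$-balls around $r^P(\lambda)$ and $r^Z(\lambda)$. Cover $\mathcal K\times[0,\bar q]$ by finitely many small neighborhoods of reference points. For large $\nu$ we conclude that:

- $\mathcal R_\nu(\lambda)$ is the convex hull of its parts in $B^P$ and $B^Z$;
- it lies in $B^Z$ if $q\le q_\infty-\delta$, and in $B^P$ if $q\ge q_\infty+\delta$.

For $|q-q_\infty|\le\delta$, the quantity $r_1+r_{-1}$ is at most $\delta$ on $B^P$ and larger than $\delta$ on $B^Z$. By concavity it is nonincreasing in $q$ along $\mathcal R_\nu$.

Let $q_\nu$ be the supremum of those $q$ in this interval for which $\mathcal R_\nu$ meets $B^Z$. Assertions 1 and 2 follow from this monotonicity. Assertion 3 follows because $\mathcal R_\nu$ has a closed graph. Since $q_\nu$ is the only value in the interval at which both balls are met, the closed graph also gives continuity. ∎

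*Proof of Theorem 1.2.* We first solve the limiting problem, which is to maximize $\min W+\mu+pM$ over $(\mu,p)$. This function is concave and tends to $-\infty$ at infinity.

A pair $(\mu,p)$ is a maximizer exactly when $(1,M)$ is an average of the points $(|r|,m(r))$ over its wells. A well with positive weight in such an average is a well for every maximizer. Some well has $m(r)>0$, and comparison with $(0,|r|,0)$ shows that $p>0$.

Put $z=(\frac{1+M}2,0,\frac{1-M}2)$. We have $r^Z=z$ exactly when $(\mu,p)=(2c_n+q,\,2c_sM)$. For these values,
$$W(z)=-c_n-c_sM^2,\qquad W(r^P)=-(2c_n+q)^2/4c_n .$$

- If $q<q_c(M)$, this pair is the unique maximizer, and $z$ is its only well.
- If $q>q_c(M)$, no maximizer has $z$ as a well. By Lemma 2.1, both wells then carry positive weight, so every maximizer is a coexistence point. It is unique, since $r^P$ determines $\mu$ and the equation $W(r^Z)=W(r^P)$ then determines $p$.

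Let $\lambda_*$ be the point so obtained. The concave functions $e_\nu$ converge locally uniformly to $\min W$. Hence maximizers $\lambda_\nu=(\mu_\nu,p_\nu,q)$ in the definition of $f_\nu(1,M,q)$ converge to $\lambda_*$.

At $\lambda=\lambda_\nu$, the given ground states have $\kappa\to0$ as $L\to\infty$. Proposition 4.1 therefore applies for $|x-y|\le R_L$, with some $R_L\to\infty$. This proves (a). It also proves the probability bound in (b), because the relation $\mathbb E\,m(r(x))\to M$ fixes the two weights.

Finally, $f_\nu$ equals $e_\nu(\lambda_\nu)+\mu_\nu\rho+p_\nu m$ on the image of $\mathcal R_\nu(\lambda_\nu)$ under $r\mapsto(|r|,m(r))$. This image contains $(1,M)$. By the preceding proof, it is the convex hull of its parts near the two wells. Since $(1,M)$ is near neither well, it lies on the required segment. ∎

### 4.2 Proof of Proposition 4.1

We choose, in this order: $\varepsilon$ small, with $\zeta=\varepsilon^6$; a large power $\ell$ of 2; a small $\beta$; and finally $\eta$. The constants $C,c$ do not depend on these choices.

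Let $u_x$ be the unit cube centered at $x$. Both $|r(x)|$ and $d^\alpha_{u_x}$ are at most $C(1+N_{u_x}/\nu)$. Apply Lemma 3.1 with $B=\Lambda$, and Lemma 2.2 with $K=s^{-1/2}$. For $0<s\le1$ and $\nu\ge\nu_0(s)$ this gives
$$\mathbb P(A)\le s\quad\Longrightarrow\quad\mathbb E\big[1_A(1+N_{u_x}/\nu)\big]\le C\sqrt s.\tag{4.1}$$
Also $|r(x)-r^\alpha|\le Cd^\alpha_{u_x}$. It therefore suffices to prove
$$\mathbb P\big(d_{u_x}^\alpha\le\zeta\text{ and }d_{u_y}^\alpha\le\zeta\text{ for a common well }r^\alpha\big)\ge1-C\varepsilon.\tag{4.2}$$
By (2.1) and translation invariance, for small $\eta$,
$$\mathbb P\big(d_{x+[-2\ell,2\ell]^3}>\zeta/2\big)\le\beta.\tag{4.3}$$
If there is only one well, this gives (4.2). From now on we assume that both $r^P$ and $r^Z$ are wells.

**Marks and types.** Choose an origin $o\in\Lambda$ uniformly at random. Starting from $o$, tile $\Lambda$ by cells, by unit cubes, and by *blocks* of side $\ell$.

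Fix $\zeta_0>0$ such that $d_u^P+d_u^Z>2\zeta_0$ for all configurations, and take $\varepsilon$ so small that $2\zeta\le\zeta_0$. Put $\varphi(s)=\frac\pi2\min\{1,(s/\zeta-1)_+\}$ and
$$f^u=(f^u_P,f^u_Z,f^u_*)=\big(\cos\varphi(d_u^P),\ \cos\varphi(d_u^Z),\ \sin\varphi(d_u)\big).$$
This is a unit vector. Given $X$, each unit cube independently receives a *mark* $\tau\in\{P,Z,*\}$ with probability $(f^u_\tau)^2$. The mark is surely $\alpha$ if $d_u^\alpha\le\zeta$, and it can be $\alpha$ only if $d_u^\alpha<2\zeta$.

Two blocks are *adjacent* if they touch. Let $\hat z$ be the cube of 27 blocks centered at the block $z$. We say that $z$ has *type* $\sigma_z=\alpha$ if at most $\varepsilon\ell^3$ unit cubes in $\hat z$ have a mark other than $\alpha$. If $z$ has neither type, it is *bad*; otherwise it is *good*. Adjacent good blocks have the same type.

By (4.3), the block containing $x$ is good, and $d^\sigma_{u_x}\le\zeta/2$ for its type $\sigma$, with probability at least $1-\beta$. If one of the two types has probability less than $\varepsilon$, then (4.2) follows. So we may assume that
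$$\mathbb P(\text{the block of }x\text{ has type }\alpha)\ge\varepsilon\qquad(\alpha=P,Z).\tag{4.4}$$

**Exploration.** Let $R\le L/2\ell$ be a power of 2. Index the blocks starting from $o$. The *grid* consists of the blocks with at least one index divisible by $R$. To *examine* a block $z$ is to read all the marks in $\hat z$.

Examine every grid block. Whenever a bad block is found, examine its neighbors. Let $\Gamma$ be the set of bad blocks found, and $[\Gamma]$ their union. Thus $\Gamma$ consists of the bad clusters that meet the grid. Put
$$g_R=\mathbb P(x\in[\Gamma]).$$
This does not depend on $x$. We have $g_{2R}\le g_R$, and $g_1\le\beta$ by (4.3).

Let $\omega$ be the list of cubes read, together with their marks. Put
$$\Theta_\omega=\prod_{u\text{ read}}f^u_{\tau_u},\qquad F_\omega=\Theta_\omega^2F,\qquad\text{so that}\quad\sum_\omega F_\omega=F .$$
Finally, choose $t$ uniformly from $\varepsilon\mathbb Z\cap[5\ell/4,7\ell/4)$, independently of everything else. Brackets $\langle\cdot\rangle$ denote the sum over $\omega$, averaged over $o$ and $t$. We set
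$$\Sigma=\langle\mathcal X_\Lambda(F_\omega)\rangle\ge0.$$

The proof is divided into four claims.

**Claim 1.** *There is a function $\bar\sigma$ from the blocks outside $\Gamma$ to $\{P,Z\}$, determined by $o$ and $\omega$, which agrees on adjacent blocks and equals $\sigma$ on examined good blocks. With probability at least $1-Rg_R$, the block of $x$ either lies in $\Gamma$ or is good with $\sigma=\bar\sigma$.*

*Proof.* Identify $\{P,Z\}$ with $\mathbb Z_2$, and extend $\sigma$ arbitrarily to the bad blocks. An undetected bad cluster $\gamma$ lies inside one compartment of the grid, so we may view it and its neighbors in $\mathbb Z^3$.

For an edge $zz'$ of the adjacency graph, put $c_\gamma(zz')=\sigma_z+\sigma_{z'}$ if it has an endpoint in $\gamma$, and $0$ otherwise. Adjacent good blocks have equal types, so $c_\gamma$ sums to zero around every triangle. Triangles generate all cycles. Hence $c_\gamma$ is the indicator of the edge boundary of a set $V_\gamma$, which we can take inside the bounding box of $\gamma$.

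Define $\bar\sigma=\sigma+\sum_\gamma1_{V_\gamma}$, summing over undetected clusters. It agrees on adjacent blocks outside $\Gamma$.

The examined blocks form a connected set that contains the grid and avoids $\gamma$. They therefore avoid $V_\gamma$, and $\bar\sigma=\sigma$ on examined good blocks. Every component of the complement of $\Gamma$ contains such a block, so $\bar\sigma$ is determined by $o$ and $\omega$.

Let $w(\gamma)$ be the number of distinct first indices in a cluster $\gamma$. A line in the first direction that meets $V_\gamma$ also meets $\gamma$. Hence $|\gamma\cup V_\gamma|\le|\gamma|\,w(\gamma)$.

Undetected clusters have $w(\gamma)<R$. On the other hand, given the tiling and the marks, a cluster with $w(\gamma)<R$ meets the grid with probability at least $w(\gamma)/R$. Therefore
$$\mathbb E\sum_{\gamma\text{ undetected}}|\gamma\cup V_\gamma|\le\mathbb E\sum_{w(\gamma)<R}|\gamma|\,w(\gamma)\le R\,\mathbb E|\Gamma| .$$
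Translation invariance completes the proof. ∎

Define
$$D=\{\operatorname{dist}(\cdot,[\Gamma])\le t\},$$
and let $U_\alpha$ be the union of the cells outside $D$ whose block has $\bar\sigma=\alpha$. Up to boundaries, $D$, $U_P$ and $U_Z$ partition $\Lambda$.

The next claim says that one pays only for the marks actually read. This accounting is borrowed from revealment estimates for decision trees [OSSS].

**Claim 2.** $\ \Sigma\le2\kappa L^3+o(1)\,(R^{-1}+g_R)L^3$.

*Proof.* Fix $o$, and read the marks one at a time according to a fixed rule. Let $P_u(X)$ be the probability, given $X$, that $u$ is read.

Consider a node of the resulting decision tree that reads $u$ and is reached with probabilities $b$ and $b'$ under $X$ and $X'$. The weight $\sqrt{bb'}$ of this node exceeds the total weight of its children by $\frac12\sqrt{bb'}\,|f^u(X)-f^u(X')|^2$. Summing over the nodes and using Cauchy–Schwarz, we get
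$$\sum_\omega\big(\Theta_\omega(X)-\Theta_\omega(X')\big)^2\le\sum_u\sqrt{P_u(X)P_u(X')}\,|f^u(X)-f^u(X')|^2.$$

A particle affects only $f^u$ for its own cube $u$. The gradient of $f^u$ in its position, and the change of $f^u$ when its spin is changed, are both at most $C/(\zeta\nu)$.

Apply the IMS localization formula to the kinetic energy and to the off-diagonal entries of $V$. For the latter use $2\sqrt{FP_u\,F'P_u'}\le FP_u+F'P_u'$, where primes denote evaluation at $X'$. We find
$$\sum_\omega\mathcal E_\Lambda(F_\omega)-\mathcal E_\Lambda(F)\le\frac C{\zeta^2\nu^3}\int F\sum_iP_{u(x_i)}\Big(1+\sum_{k\ne i}v_{1,\nu}(x_i-x_k)\Big)dX .$$

Since $v_1\le Cv_0\le CV$, the right side is at most $C(\zeta\nu)^{-2}\sum_\omega\mathcal A_{B_\omega}(F_\omega)$, where $B_\omega$ is the union of the cubes read. The expected volume of $B_\omega$ is at most $C(R^{-1}+g_R)L^3$. Lemma 3.1 now gives
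$$\Sigma\le\kappa L^3+o(1)\big[(R^{-1}+g_R)L^3+\Sigma\big],$$
and the claim follows. ∎

**Claim 3.** *If $\ell\ge\ell_0(\varepsilon)$, then $\langle\mathcal X_D(F_\omega)\rangle\ge\big(c\,\varepsilon^{2/3}\ell^2-o(1)\big)\,\mathbb E|\Gamma|$.*

*Proof.* Let $z\in\Gamma$, and let $F_\omega(X)>0$. For each $\alpha$, more than $\varepsilon\ell^3$ unit cubes in $\hat z$ have $d_u^\alpha>\zeta$.

Let $n_1$ be the number of unit cubes in $\hat z$ with $d_u>\zeta$. Let $n_2$ be the number of cubes $B\subset\hat z$ of side 2, made of unit cubes, with $d_B>\zeta_0$.

Suppose that $n_1<\varepsilon\ell^3/2$. Then the set of unit cubes in $\hat z$ with $d_u^P\le\zeta_0$ and its complement both have at least $\varepsilon\ell^3/2$ elements. In a discrete cube, the edge boundary of a set $S$ has at least $c\min(|S|,|S^c|)^{2/3}$ edges [BL]. So at least $c\,\varepsilon^{2/3}\ell^2$ faces separate our two sets.

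A cube of side 2 containing both sides of such a face has $d_B^P>\zeta_0$ and $d_B^Z>\zeta_0$. Hence $n_2\ge c\,\varepsilon^{2/3}\ell^2$.

In either case, with the constants of (2.1) and for $\ell\ge\ell_0(\varepsilon)$,
$$c(1,\zeta)\,n_1+c(8,\zeta_0)\,n_2\ge c\,\varepsilon^{2/3}\ell^2 .$$

Sum (2.1) over all cubes of these two sizes in $\hat z$, and over $z\in\Gamma$. These cubes lie in $D$ and cover each cell at most $243$ times. Every cell has excess energy at least $-o(1)|F_\omega|$ by (2.1), so we may raise all multiplicities in $D$ to $243$. Since $|D|\le C\ell^3|\Gamma|$, the claim follows. ∎

**Claim 4.** *If $Rg_R\le2\beta$, then for $\alpha=P,Z$,*
$$\langle\mathcal X_{U_\alpha}(F_\omega)\rangle\ge-C\varepsilon\ell^2\,\mathbb E|\Gamma|-C\Sigma .$$

*Proof.* Let $\mathcal S$ be the class of normalized translation-invariant states with $\mathbb E\,d_u^\alpha\le\zeta$. This plays the role of a restricted ensemble in Pirogov–Sinai theory [Za]. Put
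$$\mathcal X_*=\inf_{\mathcal S}\mathcal X_\Lambda .$$
We have $\mathcal X_*\ge0$, and $\mathcal X_*=o(1)L^3$ by Proposition 2.4. Take $G\in\mathcal S$ with $\mathcal X_\Lambda(G)\le L^3$.

*Step 1: gluing.* We apply Lemma 3.2 to $F_\omega$, $G$ and $U=U_\alpha$. Let $Y$ be the union of the unit cubes that contain a cell of $\mathcal L^+$ and have a mark other than $\alpha$.

By Claim 1, $U_P$ and $U_Z$ do not touch. So $\mathcal L$ lies in the outermost layer of cells of $D$, and the next layer inward gives hypothesis 1.

The cells of $\mathcal L^+$ lie in blocks with $\bar\sigma=\alpha$, at block distance exactly 2 from $\Gamma$. Each such block is adjacent to an examined block of type $\alpha$. Its marks have therefore all been read, and at most $\varepsilon\ell^3$ of them differ from $\alpha$. Thus $Y$ is determined by $o,t,\omega$, and hypothesis 2 holds.

As $t$ varies, a given cell belongs to $\mathcal L^+$ with probability at most $C\varepsilon/\ell$. A given unit cube contains a cell of $\mathcal L^+$ with probability at most $C/\ell$. So the average of $|Y|$ over $t$ is at most $C\varepsilon\ell^2|\Gamma|$.

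Apply Lemma 3.1 to the blocks within distance 2 of $\Gamma$, and also to $\{\operatorname{dist}(\cdot,Y)\le2\}$. This gives
$$\langle\mathcal A_E(F_\omega)\rangle\le C\varepsilon\ell^2\,\mathbb E|\Gamma|+C\Sigma .$$

The state $\tilde F=\langle F_\omega\#G\rangle$ is normalized and translation invariant. Put $\theta=\mathbb P(x\in U_\alpha)$. Subadditivity and Lemma 3.2 give
$$\mathcal X_\Lambda(\tilde F)\le\langle\mathcal X_{U_\alpha}(F_\omega)\rangle+(1-\theta)\mathcal X_\Lambda(G)+C\varepsilon\ell^2\,\mathbb E|\Gamma|+C\Sigma.\tag{4.5}$$

*Step 2: $\tilde F$ belongs to $\mathcal S$.* Let $\Omega_x$ be the event that at least one of the following occurs:

- $\operatorname{dist}(x,[\Gamma])\le3\ell$;
- the exceptional event of Claim 1;
- the event in (4.3).

Then $\mathbb P(\Omega_x)\le C\beta$. By (4.4), $\theta\ge\varepsilon-C\beta\ge\varepsilon/2$.

Outside $\Omega_x$ there are two cases. If $x\in U_\alpha$, the output in $u_x$ is the original configuration, and it has $d^\alpha_{u_x}\le\zeta/2$. If $x\notin U_\alpha$, the output in $u_x$ is the independent sample of $G$. On $\Omega_x$ we use (4.1) and $\rho_G\le C$. Thus, in the state $\tilde F$,
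$$\mathbb E\,d^\alpha_{u_x}\le\theta\zeta/2+(1-\theta)\zeta+C\sqrt\beta\le\zeta,$$
provided $C\sqrt\beta\le\varepsilon\zeta/4$.

*Step 3.* By Step 2, the left side of (4.5) is at least $\mathcal X_*$. Let $\mathcal X_\Lambda(G)\downarrow\mathcal X_*$ and use $\theta\mathcal X_*\ge0$. ∎

**Conclusion.** Suppose that $Rg_R\le2\beta$. Adding Claims 3 and 4, we obtain
$$C\Sigma\ge\big(c\,\varepsilon^{2/3}\ell^2-C\varepsilon\ell^2-o(1)\big)\,\mathbb E|\Gamma| .$$
With $\varepsilon$ small, $\ell$ large and $\eta$ small, the bracket is at least $1$. Since $\mathbb E|\Gamma|=g_RL^3/\ell^3$, Claim 2 gives
$$Rg_R\le C\ell^3R\kappa+o(1),$$
where the $o(1)$ is independent of $R$. So for small $\eta$, and whenever $R\kappa\le\eta$,
$$Rg_R\le2\beta\quad\Longrightarrow\quad Rg_R\le\beta .$$
We know that $g_1\le\beta$ and $2Rg_{2R}\le2Rg_R$. By induction, $Rg_R\le\beta$ for all powers of two $R\le L/2\ell$ with $R\kappa\le\eta$.

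Take the least power of two $R$ with $\ell R\ge|x-y|_\infty$. It satisfies both restrictions, since $R\le1+|x-y|$. Join $x$ to $y$ by $R+1$ points with steps of sup norm at most $\ell$.

With probability at least $1-2\beta$, none of these points lies in $[\Gamma]$. Then $\bar\sigma$ takes the same value at $x$ and $y$. If moreover neither $\Omega_x$ nor $\Omega_y$ occurs, the event in (4.2) holds. Its probability is therefore at least $1-C\beta$. This proves Proposition 4.1. ∎

### 4.3 Some additional issues

**The critical curve.** The limiting curve $q_c(M)$ is the Thomas–Fermi threshold (compare [CCS], and [MAK] for $c_s\ll c_n$). It is smooth, strictly increasing, and vanishes at $M=0$, which are the properties suggested in [LC2] for traps. It satisfies
$$q_c(M)<c_sM^2<2c_s\big(1-\sqrt{1-M^2}\big).$$
The last expression is the threshold obtained by assuming a spatially uniform condensate. So the many-body gas becomes three-component strictly earlier than that assumption predicts.

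**What remains open.** Theorem 1.1 gives a sharp critical surface at each small density. Theorem 1.2 locates the onset of separation only up to a window that shrinks as $\nu\to\infty$. We have not shown that the polar phase has exactly zero magnetization.

The argument is for zero temperature and a homogeneous gas. It uses boundedness of $V$ in (3.4), and the inequality $v_1\ge v_2$ for the sign structure. Hard cores and general odd-channel potentials are therefore not covered.

## Appendix: Proofs of Propositions 2.3 and 2.4

### A.1 The lower bound

We combine Dyson's lemma with the use of the kinetic energy outside small balls, an idea from [LS]. In this subsection, constants may depend on $|B|$.

Fix the particles outside $B$ and drop their interaction. It then suffices to treat a normalized symmetric $N$-particle function $\psi\ge0$ on $B$. We may assume that its energy $\mathcal E_B$ is at most 1, since $W_*\le0$. By Lemma 2.2, both $N$ and the kinetic energy are then at most $C\nu$.

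Divide $B$ into subcubes of side $h$, and put $R_1=s\nu^{-1/3}$ with $s$ small. Call a particle *isolated* if it is farther than $2R_1$ from all other particles and farther than $R_1$ from the faces of the subcubes.

Let $r$ be the step function equal to the numbers of particles of each spin in a subcube, divided by $\nu h^3$. Define $\hat r$ in the same way, counting only isolated particles.

For fixed positions of the others, the positions at which particle 1 is not isolated have volume at most $Cs^3+o(1)$. The Hölder and Sobolev inequalities give
$$\mathbb E\int_B|r-\hat r|\le Cs^2+o(1).\tag{A.1}$$

**Interaction.** Fix $x_2,\dots,x_N$, and regard $f=\psi(\cdot,x_2,\dots,x_N)$ as a function with values in spin space. Consider the disjoint balls $B_k$ of radius $R_1$ around those $x_k$ that are isolated among $x_2,\dots,x_N$. Let $S_k$ be the shell $R_1/2<|x-x_k|<R_1$.

Dyson's lemma [LY, Lemma 3.3] states that, on a ball centered at $0$,
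$$\int|\nabla f|^2+\tfrac12v|f|^2\ge a\int U|f|^2 .$$
Here $v\ge0$ has scattering length $a$, and $U\ge0$ is radial, vanishes within the range of $v$, and has $\int U\le4\pi$.

We have $V\ge v_0\Pi_0+v_2(1-\Pi_0)$. Apply the lemma in each of these two channels. With $\mathsf a=a_0\Pi_0+a_2(1-\Pi_0)$, we get
$$\int_{B_k}|\nabla f|^2+\tfrac12\langle f,V_\nu f\rangle\ge\frac{4\pi}{\nu|S_k|}\int_{S_k}\langle f,\mathsf a_{1k}f\rangle .$$

Now replace the average over $S_k$ by the average over the subcube containing $x_k$. To estimate the error, compare both averages with $\langle\bar f,\mathsf a_{1k}\bar f\rangle$, where $\bar f$ is the mean of $f$ on each subcube. A subcube contains at most $Ch^3/R_1^3$ balls. So the total error is at most
$$\frac C{\nu R_1^3}\|f-\bar f\|\,\|f\|\le Cs^{-3}h\,\|\nabla f\|\,\|f\| .$$

Multiply by $N/\nu$ and integrate over $x_2,\dots,x_N$. As $\mathsf a\ge0$, we may keep only pairs of isolated particles. Up to an error $Cs^{-3}h$, we obtain the expectation of
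$$\frac{4\pi}{\nu^2h^3}\sum\mathsf a_{ik},$$
summed over ordered pairs of isolated particles in the same subcube.

Consider $n$ spins with occupation numbers $n_1,n_0,n_{-1}$. A symmetric matrix $M$ with nonnegative entries is bounded above by the diagonal matrix $(Mw)/w$, for any positive vector $w$. Taking $w=\sqrt{n_1!\,n_0!\,n_{-1}!}$ gives
$$3\sum_{i\ne k}(\Pi_0)_{ik}\le n_0(n_0-1)+4n_1n_{-1}+2\sqrt{n_0(n_0-1)(n_1+1)(n_{-1}+1)}+2\sqrt{(n_0+1)(n_0+2)n_1n_{-1}} .$$
The right side is at most $(n_0+2\sqrt{n_1n_{-1}})^2+Cn^{3/2}$.

Add the one-body terms and use (A.1). The energy used so far is at least
$$\mathbb E\int_BW(\hat r)-C(s^2+s^{-3}h)-o(1).\tag{A.2}$$

**Remaining kinetic energy.** Let $f_B$ be the mean of $f$ over $B$. The balls have total volume at most $Cs^3$. The Sobolev–Poincaré and Hölder inequalities give
$$\|f-f_B\|_2^2\le C\|\nabla f\|_{6/5}^2\le C\int_{B\setminus\bigcup B_k}|\nabla f|^2+Cs^2\|\nabla f\|_2^2 .$$
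The unused kinetic energy is thus at least $c\,n_+/\nu-Cs^2$. Here, with $F$ the state defined by $\psi$,
$$n_+=N-\frac1{|B|}\sum_j\Big\|\int_B\sqrt{F_{(x,j)}}\,dx\Big\|_2^2 .$$

Fix $j$. For a subcube $Q$, let $n_Q$ be its number of spin-$j$ particles, and put $F_Q=\int_QF_{(x,j)}\,dx$. Then $\int_Q\sqrt{F_{(x,j)}}\,dx\le h^{3/2}\sqrt{F_Q}$. Use $2\sqrt{F_QF_{Q'}}\le bF_Q+F_{Q'}/b$ with $b^2=(n_{Q'}+1)/(n_Q+1)$. This gives
$$\int\sqrt{F_QF_{Q'}}\,dX\le\mathbb E\sqrt{(n_Q+1)(n_{Q'}+1)} .$$
It follows that
$$n_+/\nu\ge\mathbb E\sum_j\int_B\big(\sqrt{r_j}-(\sqrt{r_j})_B\big)^2-o(1).\tag{A.3}$$

**Conclusion.** By (A.1)–(A.3),
$$\mathcal E_B-W_*|B|\ge c\,\mathbb E\,\Xi-C(s^2+s^{-3}h)-o(1),$$
where $c$ and $C$ are independent of $s$ and $h$, and
$$\Xi=\int_B\Big(W(\hat r)-W_*+|r-\hat r|+\sum_j\big(\sqrt{r_j}-(\sqrt{r_j})_B\big)^2\Big).$$

Suppose that $\Xi\to0$ along a sequence of pairs $(r,\hat r)$ with bounded integrals. Along a subsequence, both converge in $L^1$ to the same constant. By Fatou's lemma this constant is a well. Also, $d_B(X,r^*)\le C\|r-r^*\|_{L^1}+Ch$ for every $r^*$.

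Hence, for small $h$, the inequality $d_B>\zeta$ implies $\Xi\ge c(|B|,\zeta)$. Choosing first $s$ and then $h$ small makes the error arbitrarily small. This proves Proposition 2.3. ∎

### A.2 The upper bound

For $r=0$ take the vacuum. Otherwise, let $B$ be a cube whose side $L'$ is a large power of 2. Choose $\varphi\in C_c^\infty(B)$ with $0\le\varphi\le1$ and $|\nabla\varphi|\le2$, equal to 1 at distance at least 1 from $\partial B$. Let $u$ be the normalized spinor proportional to $(\varphi\sqrt{r_j})_j$. Put $N=\lfloor\nu|r|\int\varphi^2\rfloor$ and $\Phi=u^{\otimes N}$.

For $J=0,2$, let $f_J$ be the zero-energy scattering solution of $v_J$, normalized to 1 at a large radius $b$ and extended by 1. Then
$$\int|\nabla f_J|^2+\tfrac12v_Jf_J^2=\frac{4\pi a_J}{1-a_J/b}.$$
Define
$$\Psi=\Big(1-\sum_{i<k}\omega_{ik}\Big)\Phi,\qquad\omega_{ik}=\sum_{J=0,2}\big(1-f_J(\nu(x_i-x_k))\big)(\Pi_J)_{ik}.$$

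Let $\nu\to\infty$ with $L'$ and $b$ fixed. Under $|\Phi|^2$, the number of pairs at distance at most $b/\nu$ has second moment $O(1/\nu)$. The same holds for the pairs other than $(1,2)$, conditionally on $x_1$ and $x_2$. Hence $\|\Psi-\Phi\|=o(1)$, and
$$\big\|V_\nu(x_1-x_2)^{1/2}\big(\Psi-(1-\omega_{12})\Phi\big)\big\|^2=O(\nu^{-2}).$$

The gradient $\nabla_1\Psi$ has two parts. The part containing $\nabla u$ has norm at most $CL'^{-1/2}+o(1)$. The other part has squared norm $(N-1)\|(\nabla\omega_{12})\Phi\|^2+O(\nu^{-2})$.

The spin part of $u\otimes u$ is symmetric, so $v_1$ does not enter the leading term. The scattering identity now gives
$$\frac{\langle\Psi,H\Psi\rangle}{\nu|B|\,\|\Psi\|^2}\le W(r)+C\big(b^{-1}+L'^{-1/2}\big)+o(1),$$
where $C$ depends on $r$.

Tile $\Lambda$ by copies of $B$, and place independent copies of $|\Psi|^2/\|\Psi\|^2$ in them. For large $\nu$ they do not interact. Average over translations, which does not raise the energy.

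The law of $\Psi$ is close in total variation to that of $N$ independent particles. The law of large numbers therefore gives $\mathbb E\,d_{u'}(X,r)\le C/L'+o(1)$ for every unit cube $u'$. Since $b$ and $L'$ are arbitrary, Proposition 2.4 follows. ∎
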